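# Mutually avoiding islands, exponentially large holes, and the big-line–big-clique conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently large point set in general position in $\mathbb R^d$ contains two large mutually avoiding subsets whose joint convex hull contains no other point of the set. This has three consequences. First, every sufficiently large set in general position in $\mathbb R^d$, $d\ge2$, has a hole with $3\cdot2^{d-1}$ vertices. The previous bound was $2d+1$. Second, the big-line–big-clique conjecture of Kára, Pór and Wood holds for all values of its parameters. Third, Bárány's conjecture on empty triangles with a common edge holds.

## 1. Introduction

All point sets are finite. A subset $X\subseteq P$ is an *island* of $P$ if $P\cap\operatorname{conv}X=X$. A *hole* is an island in convex position, or equivalently a set all of whose subsets are islands.

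Let $P\subset\mathbb R^d$ be in general position. Disjoint sets $A,B\subseteq P$, each with more than $d$ points, are *mutually avoiding* if no hyperplane spanned by points of one meets the convex hull of the other. Aronov et al. [2] introduced this notion and showed that large mutually avoiding subsets always exist. Their convex hull may, however, contain many other points of $P$.

We call $(A,B)$ a *$K$-pair* if $A$ and $B$ are mutually avoiding, $|A|=|B|=K$, and $A\cup B$ is an island.

**Theorem 1.** *For all $K>d\ge2$, every sufficiently large set in general position in $\mathbb R^d$ contains a $K$-pair.*

### Holes in higher dimensions

Let $h(d)$ be the largest $k$ such that every sufficiently large set in general position in $\mathbb R^d$ has a hole of size $k$. Results of Horton [15], Gerken [13] and Nicolás [17] give $h(2)=6$. For $d\ge3$ the best known general bounds were
$$2d+1\le h(d)=O(4^dd\log d).$$
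The lower bound was proved by Valtr [19] in 1992. The upper bound is due to Bukh, Chao and Holzman [10], who suspected that exponentially large holes always exist. Such holes were known to occur in Horton-type sets [3, 10].

**Theorem 2.** *For $d\ge3$ we have $h(d)\ge2h(d-1)$. Hence $h(d)\ge3\cdot2^{d-1}$ for all $d\ge2$.*

Together with [10], this gives $h(d)=2^{\Theta(d)}$.

### Visibility

Two points of a planar set $P$ are *visible* if the open segment between them contains no point of $P$. Kára, Pór and Wood [16] conjectured the following statement.

**Theorem 3.** *For all $k$ and $\ell$, every sufficiently large finite planar set contains $\ell$ collinear points or $k$ pairwise visible points.*

For $\ell\ge4$ this was known when $k\le4$ [16], when $k=5$ [1], and, by recent work of Bonnet [8], when $(k,\ell)=(6,4)$. The case $(7,4)$ was open; see [7] for partial progress.

### Empty triangles

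Bárány conjectured the following statement (see [6]). It was known for $k\le10$ [5].

**Theorem 4.** *For every $k$, every sufficiently large planar set in general position contains $k$ empty triangles with a common edge.*

Our proofs use compactness, and we give no explicit bounds for "sufficiently large".

### Method

Sections 2 and 3 deduce Theorems 2–4 from Theorem 1. The doubling in Theorem 2 is the mechanism that produces large holes in Horton sets.

Theorem 1 is proved in three steps.

- Section 4 finds a planar island containing a thin cluster followed by a much wider gap. The idea of growing a cluster inside ever thinner ellipses comes from work of Solan, Solomon and Weiss on Danzer sets [18].
- Section 5 turns this gap into a $K$-pair. We parametrize lines by the numbers of points they cut off, as in [4], and differentiate two monotone functions of these parameters.
- Section 6 lifts the result from $\mathbb R^{d-1}$ to $\mathbb R^d$. It begins with a low-crossing construction in the spirit of Chazelle and Welzl [12].

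We use Helly's theorem, the product Ramsey theorem, the sunflower lemma, the minimax theorem, and the following three results.

**(T1) Six-partition** [9]. For a planar set of $n>12$ points in general position, there are three distinct concurrent lines such that each of the six closed sectors contains at least $n/6$ points. This follows from the version for continuous measures by replacing the points with small discs.

**(T2) Differentiability** [11]. A real function on an open square that is nondecreasing in each variable is totally differentiable almost everywhere.

**(T3) Nets** [14]. For every $d$ and $\gamma>0$ there is $s$ with the following property. Given a probability measure on finitely many hyperplanes in $\mathbb R^d$, one can choose at most $s$ of them so that every closed segment met by hyperplanes of total measure at least $\gamma$ meets a chosen hyperplane.

## 2. Closed sets

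We use three elementary facts throughout. The intersection of $P$ with a convex set is an island, intersections of islands are islands, and an island of an island is an island.

Let $A,B\subset\mathbb R^d$ be mutually avoiding, with $d\ge2$. Their hulls are disjoint. Indeed, $\operatorname{conv}B$ misses the boundary of $\operatorname{conv}A$, and it cannot lie inside $\operatorname{conv}A$ because the hyperplanes spanned by $B$ miss $\operatorname{conv}A$.

Call $X\subseteq A$ *closed* if $A\cap\operatorname{conv}(X\cup B)=X$, and define closed subsets of $B$ symmetrically. Intersections of closed sets are closed. If $X\subseteq A$ and $Y\subseteq B$ are closed, then $X\cup Y$ is an island of $A\cup B$.

**Lemma 5.** *Fix $b\in B$.*

1. *A set $X\subseteq A$ is closed if and only if $A\cap\operatorname{conv}(X\cup\{b\})=X$.*
2. *If $H$ is an open halfspace whose closure contains $b$, then $A\cap H$ is closed.*
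3. *The set $A$ has a linear order in which every interval is closed. In the plane, the angular order around $b$ is such an order.*

*Proof.* (1) If $a\in A\cap\operatorname{conv}(X\cup B)$, then $a\in\operatorname{conv}(X\cup\{z\})$ for some $z\in\operatorname{conv}B$. As $z$ moves along a segment to $b$, the set $A\cup\{z\}$ stays in general position. Hence $a\in\operatorname{conv}(X\cup\{b\})$.

(2) This follows from (1), since $H\cup\{b\}$ is convex.

(3) Choose affine functions $f,g$ vanishing at $b$ such that $g>0$ on $A$ and $f/g$ is injective on $A$. Order $A$ by $f/g$ and apply (2). ∎

## 3. The three applications

**Proof of Theorem 2.** Take a $K$-pair $(A,B)$ with $K$ large, and fix $b\in B$. Project $A$ centrally from $b$ to a hyperplane separating $b$ from $A$. The image is in general position in $\mathbb R^{d-1}$, so it has a hole of size $h(d-1)$. Let $X\subseteq A$ be the preimage of this hole.

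Every subset of $X$ projects to an island, so it is closed by Lemma 5(1). In the same way, $B$ has a subset $Y$ of size $h(d-1)$ all of whose subsets are closed. Every subset of $X\cup Y$ is then an island, so $X\cup Y$ is a hole. ∎

**Remark.** Theorem 1 also gives a new proof of the base case $h(2)\ge6$. Take a planar $6$-pair, and list $A$ as $a_1,\dots,a_6$ in angular order around $b\in B$. If $a_i$ lies in the triangle $ba_{i-1}a_{i+1}$ for all $2\le i\le5$, then $A$ is a convex chain and hence a hole. Otherwise, all subsets of some triple $\{a_{i-1},a_i,a_{i+1}\}$ are closed. The same alternative holds for $B$, and two such triples form a hole.

**Proof of Theorem 4.** In a planar $K$-pair, two consecutive points of $A$ form a closed set, and so does each single point of $B$. This gives $K$ empty triangles with a common edge. ∎

**Proof of Theorem 3.** Suppose $P$ has no $\ell$ collinear points. We show that for every $n$, if $P$ is large enough, there are a point $a\in P$ and an island $Q\not\ni a$ of at least $n$ points, all visible from $a$. Visibility within an island agrees with visibility in $P$, so the theorem follows by induction on $k$.

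Perturb $P$ to a set $P'$ in general position. Make the perturbation so small that noncollinear triples keep their orientations, and points interior to the hull of a subset remain interior to it. Take a $K$-pair $(A',B')$ in $P'$ with $K$ large. Replace $A'$ by $2\ell+1$ points consecutive in its angular order, which is the same around all points of $B'$. The union $A'\cup B'$ is still an island.

Let $A=\{a_1,\dots,a_{2\ell+1}\}$ and $B$ be the corresponding subsets of $P$. Put $a=a_{\ell+1}$ and $H=\operatorname{conv}(A\cup B)$. Then
$$P\cap\operatorname{int}H\subseteq A\cup B.$$

We claim that no line through $a$ contains two points of $B$. Let $b\in B$. In $P'$, the line $ab$ separates the first $\ell$ points of $A'$ from the last $\ell$. In $P$, fewer than $\ell$ points lie on this line, so $A$ has points strictly on both sides. If the line contained another point $b^*\in B$, then the perturbed line $bb^*$ would meet $\operatorname{conv}A'$. This proves the claim.

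Draw from $a$ the four axis-parallel rays and the rays through the other points of $A$. They cut the plane into at most $2\ell+4$ open convex wedges containing no point of $A$. For large $K$, one such wedge $W$ contains at least $n(n+3)$ points of $B$.

The island $Q_0=P\cap W\cap\operatorname{int}H$ is contained in $B$. Its points are visible from $a$, since a blocker would be a second point of $Q_0$ on the same ray. If $|Q_0|\ge n$, we are done.

Otherwise, the rays through $Q_0$ cut $W$ into at most $n$ wedges, one of which contains at least $n+2$ points of $B$. Let $b,b^*$ be the first and last of these points, and let $W'$ be the open wedge between their rays. The island $Q=P\cap W'\cap H$ has at least $n$ points. For $q\in Q$, the points $b,b^*$ lie strictly on opposite sides of the line $aq$. So the open segment $aq$ lies in $W'\cap\operatorname{int}H$, which contains no point of $P$. ∎

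## 4. Finding a gap

From now on, all point sets are in general position. A *coordinate* on a planar set is a function $t=f/g$, where $f,g$ are affine and $g$ is positive on the set. Points that are consecutive in an injective coordinate form an island. When needed, we break ties by perturbing the coordinate slightly.

An *$(\varepsilon,n)$-gap* is an island $A\cup Z\cup B$ with an injective coordinate $t$ such that the parts occur in the order $A,Z,B$, and
$$|A|=|B|=n,\qquad |Z|\le2n,\qquad \operatorname{diam}t(A)<\varepsilon\operatorname{dist}\big(t(A),t(B)\big).$$

**Proposition 6.** *For every $0<\varepsilon<1$ and $n_0\ge2$, every sufficiently large planar set has an $(\varepsilon,n)$-gap for some $n\ge n_0$.*

*Proof.* Suppose $P_1,P_2,\dots$ are counterexamples with $|P_i|\to\infty$. All constants may depend on $\varepsilon$ and $n_0$.

**Step 1.** *For all $k$ and $R$ there is $C=C(k,R)$ such that no island of any $P_i$ has a coordinate $t$ with at least $C$ values in $(-\infty,0]$, at most $k$ in $(0,1)$, and at least $C$ in $[1,R]$.* Values are counted with multiplicity.

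Put $m=\max(k,n_0)$, $J=\lceil R/\varepsilon\rceil$ and $C=2^Jm$. Suppose such a coordinate exists, and let $t_1\le t_2\le\cdots$ be its values in $[1,R]$. By telescoping, $t_{2n}-t_n<\varepsilon$ for some $n=2^jm$ with $0\le j<J$.

Let $A$ consist of the points numbered $n+1,\dots,2n$, and let $B$ consist of the last $n$ points with $t\le0$. At most $n+k\le2n$ points lie between them. This is a gap for the coordinate $-t$, a contradiction.

**Step 2.** *After an affine normalization of each $P_i$, the following holds for every $\theta>0$. The minimum number of points of $P_i$ in an open cone of angle $\theta$ with apex at the origin tends to infinity with $i$.*

Apply (T1), and normalize so that the six sectors have apex at the origin and angle $\pi/3$. Suppose that for infinitely many $i$, some cone of angle $\theta$ contains at most $k$ points. After decreasing $\theta$ and rotating, we may assume that this cone lies in a sector $S$ symmetric about the positive $y$-axis.

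Use the coordinate $x/y$ on the island $P_i\cap\{y>0\}$. The sector $S$ maps into $[-1,1]$, and the cone maps to an interval of length at least $\theta$. On one side of this interval, $S$ supplies at least $|P_i|/12-k-1$ points. On the other side, the adjacent sector supplies at least $|P_i|/6-2$ points. After an affine change of the coordinate, this contradicts Step 1 with $R=2/\theta$.

The conclusion of Step 2 is preserved by linear maps whose condition numbers are bounded independently of $i$.

**Step 3: a thin cluster.** Call an integer $k$ *isolated* if for every $\rho>1$ there is $\Lambda$ with the following property. For infinitely many $i$, some closed ellipse $E$ centred at the origin, with axis ratio at most $\Lambda$, satisfies
$$|P_i\cap E|=|P_i\cap\rho E|=k.$$
Tiny discs show that $0$ or $1$ is isolated. Let $k$ be the largest isolated integer below $n_0$. Fix $\rho\ge2$ witnessing that no integer strictly between $k$ and $n_0$ is isolated, and put $R=\rho^{n_0}$.

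Let $0<\delta<1/R$ be a constant to be chosen later. Since $k$ is isolated, for infinitely many $i$ we can apply a linear map, of condition number bounded independently of $i$, so that:

- exactly $k$ points of $P_i$ lie in the disc of radius $\delta$ about the origin;
- no other point lies in the open unit disc;
- $(1,0)\in P_i$.

We work in these coordinates, with $i$ large.

Let $E_j$ be the ellipse centred at the origin with horizontal semiaxis $\rho^j$ and vertical semiaxis $\delta\rho^j$. Then $E_0$ contains more than $k$ points. The axis ratios of these ellipses in the old coordinates are bounded independently of $i$. By the choice of $\rho$, whenever $E_j$ contains fewer than $n_0$ points, $E_{j+1}$ contains strictly more. Hence
$$\big|P_i\cap\big([-R,R]\times[-\delta R,\delta R]\big)\big|\ge n_0. \tag{1}$$

**Step 4.** *The disc of radius $4R$ about the origin contains at most $C'$ points, where $C'$ does not depend on $\delta$.*

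Consider the convex region $W=\{|y|\le\frac12-\frac{x}{16R}\}$. Its part with $0<x<\frac12$ lies in the open unit disc, so it contains at most $k$ points. Its part with $x\le0$ contains a cone with apex at the origin, so it contains at least $C(k,8R)$ points when $i$ is large. By Step 1 with $t=2x$, its part with $\frac12\le x\le4R$ has fewer than $C(k,8R)$ points.

This last part contains every $p$ with $1\le|p|\le4R$ and $|\arg p|\le1/(16R)$. Applying the same argument to $O(R)$ rotated copies of $W$ proves the claim.

**Step 5: the contradiction.** Consider the island $P_i\cap\{y\ge-\delta R,\ |x|\le2R+y\}$, with the nonnegative coordinate $t=y+\delta R$. By Step 2, its size tends to infinity. By (1), at least $n_0$ of its points have $t\le2\delta R$. By Step 4, at most $C'$ have $t\le1$.

Choose $\delta$ so that $2\delta R(2/\varepsilon)^{C'+1}\le1$. Then there is $s\ge2\delta R$ with $2s/\varepsilon\le1$ such that $t$ takes no value in $(s,2s/\varepsilon]$. Let $A$ consist of the points with $t\le s$, and let $B$ consist of the next $|A|$ points. They form a gap with $Z=\varnothing$, a contradiction. ∎

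## 5. Theorem 1 in the plane

We regard nonvertical lines as affine functions of $x$. Fix $K\ge3$.

### 5.1 A criterion for a $K$-pair

**Lemma 7.** *For every $T$ there is $R$ with the following property. Let $X$ be a planar set. For $1\le t\le R$, let $L_t$ and $L'_t$ be the sets of points of $X$ on or below lines $\ell_t$ and $\ell'_t$. Suppose that:*

- *$L_1\subsetneq\dots\subsetneq L_R$ and $L'_1\subseteq\dots\subseteq L'_R$;*
- *$|L_t\triangle L'_t|\le T$ for all $t$;*
- *at least $K^3$ points belong to every $L'_t\setminus L_t$.*

*Then $X$ contains a $K$-pair.*

*Proof.* By the sunflower lemma we may pass to a subsequence, as long as we wish, in which each point lies either in all the sets $L_t\triangle L'_t$ or in at most one. Call points of the second kind *ordinary*.

For a point of the first kind, monotonicity shows that membership in $L_t$ and in $L'_t$ does not depend on $t$. An ordinary point of $L_t\cup L'_t$ belongs to $L_{t+1}\cap L'_{t+1}$.

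Put $C=\bigcap_t(L'_t\setminus L_t)$, so that $K^3\le|C|\le T$. Let $s_j=1+j(K+3)$ for $j\ge0$. For $1\le j\le T^2+1$, define
$$D_j=\big(L'_{s_j-1}\setminus L_{s_{j-1}+1}\big)\setminus C.$$
Then $C\cup D_j$ is an island, and $D_j$ consists of ordinary points. It contains $L_{s_j-2}\setminus L_{s_{j-1}+1}$, so $|D_j|\ge K$. Moreover, $D_j$ is disjoint from $L_{s_{j-1}}\cup L'_{s_{j-1}}$ and contained in $L_{s_j}\cap L'_{s_j}$.

Let $c\in C$ and $j\ge0$. Some convex combination of $\ell_{s_j}$ and $\ell'_{s_j}$ passes through $c$. The sets $D_1,\dots,D_j$ lie on or below this line, and all later ones lie strictly above it. Therefore $c$ lies in none of the hulls $\operatorname{conv}D_j$, and no ray from $c$ meets two of them. Each line spanned by $C$ thus meets at most two of these hulls, so some $\operatorname{conv}D_j$ misses all such lines.

The set $C$ lies on or below $\ell'_1$, while $D_j$ lies strictly above it. By sweeping a line almost parallel to $\ell'_1$, we obtain an island $C\cup A$ with $A\subseteq D_j$ and $|A|=K$.

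All points of $\operatorname{conv}A$ see $C$ in the same angular order. Each line spanned by $A$ splits this order into an initial and a final segment. Among $K^2$ disjoint blocks of $K$ consecutive points of $C$, some block $B$ is split by none of these $\binom K2$ lines. Hence $A$ and $B$ are mutually avoiding.

Finally, let $c\in C\setminus B$. For every $a\in\operatorname{conv}A$, all of $B$ lies strictly on one side of the line $ac$. So $c$ lies on no segment from $\operatorname{conv}A$ to $\operatorname{conv}B$, and $A\cup B$ is an island. ∎

### 5.2 Rank coordinates

Suppose there are arbitrarily large planar sets with no $K$-pair. Take an $(\varepsilon^2,n)$-gap $X=A\cup Z\cup B$ in one of them. Shift its coordinate so that $\min t(A)=0$, and put $\tau=\max t(A)$. Apply a projective transformation whose first coordinate is
$$x=\frac{t}{t+\tau/\varepsilon}.$$
Its denominator is positive on $\operatorname{conv}X$, so it preserves the islands and $K$-pairs of $X$. The abscissae are now distinct, the parts occur from left to right in the order $A,Z,B$, and
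$$x(A)\subset[0,\varepsilon],\qquad x(B)\subset[1-\varepsilon,1].$$
By Proposition 6, there is a sequence of such sets $X$, none containing a $K$-pair, with $n\to\infty$ and $\varepsilon\to0$. We assume $\varepsilon<1/6$.

Consider the $n^2$ lines joining a point of $A$ to a point of $B$. Give such a line the coordinates $(r,q)\in[n]^2$ if exactly $r$ points of $A$ and $q$ points of $B$ lie on or below it.

Two lines with the same $q$ must cross over the interval $\operatorname{conv}x(B)$, since otherwise the higher one would have larger $q$. Likewise, two lines with the same $r$ cross over $\operatorname{conv}x(A)$. Thus distinct lines have distinct coordinates, and each $(r,q)$ belongs to exactly one line $\ell(r,q)$. Let $L(r,q)$ be the set of points of $X$ on or below it.

The line $\ell(r+1,q)$ is higher than $\ell(r,q)$ to the left of their crossing. So in passing from $L(r,q)$ to $L(r+1,q)$:

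- the only change in $A$ is that the point of $A$ on $\ell(r+1,q)$ enters;
- points of $Z$ can enter but cannot leave;
- equally many points of $B$ enter and leave, and all those entering lie to the left of all those leaving.

Reflection in $x=\frac12$ gives the corresponding statements for increasing $q$.

For $b\in B$, let $w(b)\in[n]$ be its rank in $B$ counted from the right. For $a\in A$, let $w(a)\in[n]$ be its rank in $A$ counted from the left. Define
$$\Psi(r,q)=\sum_{b\in B\cap L(r,q)}w(b),\qquad \Phi(r,q)=\sum_{a\in A\cap L(r,q)}w(a).$$
Both functions are nondecreasing in both variables.

Put $F(r,q)=\Psi(r+1,q)-\Psi(r,q)$ and $F(r,0)=0$. Call $(r,q)$ a *change* if $B\cap L(r+1,q)\ne B\cap L(r,q)$. If $b\in B$ enters and $b'\in B$ leaves at this change, then
$$0<w(b)-w(b')\le F(r,q). \tag{2}$$

**Lemma 8.**

1. *$\sum_{r,q}|L(r+1,q)\triangle L(r,q)|\le5n^2$, and the same bound holds for steps in $q$.*
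2. *For every $\theta>0$, at most $2\theta n^2$ changes satisfy $F(r,q)+F(r,q-1)\le\theta n$.*

*Proof.* Let $r<n$, and let $c$ be the point of $B$ on $\ell(r,q)$. Rotate this line about $c$, raising its left side, until it meets the next point of $A$. The result is $\ell(r+1,q')$ for some $q'$. Let $S(r,q)$ be the set of points of $B\setminus\{c\}$ swept by the rotation.

For a fixed $c$, these rotations sweep disjoint sets. Hence each ordered pair $(c,b)$ with $b\in S(r,q)$ arises from at most one $(r,q)$. In particular, $\sum|S(r,q)|\le n^2$.

(1) Since $|q'-q|\le|S(r,q)|$, at most $2|S(r,q)|$ points of $B$ lie in $L(r+1,q)\triangle L(r,q)$. So $B$ contributes at most $2n^2$ to the sum. The set $A$ contributes at most $n^2$, and $Z$ contributes at most $n|Z|\le2n^2$. Steps in $q$ are symmetric.

(2) For each change we find $b\in S(r,q)$ with
$$|w(b)-w(c)|\le F(r,q)+F(r,q-1).$$

- If $q'>q$, then $c$ leaves at $(r,q)$. Any point $b\in B$ entering there belongs to $S(r,q)$, and inequality (2) applies.
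- If $q'<q$, then $c$ enters at $(r,q-1)$. Any point $b$ leaving there belongs to $S(r,q)$, and inequality (2) applies at $(r,q-1)$.
- If $q'=q$, take points $b$ entering and $b'$ leaving, both in $B$. Then $b\in S(r,q)$ and $w(b)>w(c)>w(b')$, and inequality (2) applies.

At most $2\theta n^2$ ordered pairs satisfy $0<|w(b)-w(c)|\le\theta n$, which proves the claim. ∎

The next lemma is where the thinness of $A$ and $B$ is used.

**Lemma 9.** *Let $r_0<r_1$ and $q_0<q_1$ lie in $[n]$. Then at least one of the following holds:*

- *$\Psi(r_1,q)-\Psi(r_0,q)\le12\varepsilon n^2$ for some $q\in[q_0,q_1]$;*
- *$\Phi(r,q_1)-\Phi(r,q_0)\le12\varepsilon n^2$ for some $r\in[r_0,r_1]$.*

*Proof.* Among the lines with coordinates in $[r_0,r_1]\times[q_0,q_1]$, maximize $|\ell'(x)-\ell(x)|$ over all pairs $\ell,\ell'$ and $x\in\{0,1\}$. By symmetry, suppose the maximum is attained at $x=1$. After a vertical shear, translation and scaling, we have $\ell\equiv0$ and $\ell'(1)=1$. All the lines under consideration then have slope at most $2$ in absolute value.

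By averaging, there is $t\in[\frac13,\frac23]$ such that at most $12\varepsilon n$ points $b\in B$ satisfy $|y(b)-t|\le2\varepsilon$. Put $B_t=\{b\in B:y(b)\le t\}$ and $q=|B_t|$. Since $\ell\le t\le\ell'$ on $[1-\varepsilon,1]$, we have $q\in[q_0,q_1]$.

Let $r\in[r_0,r_1]$ and $\lambda=\ell(r,q)$. The sets $B\cap L(r,q)$ and $B_t$ have equal size. If $b$ belongs only to the first and $b'$ only to the second, then
$$t<y(b)\le\lambda(x(b))\le\lambda(x(b'))+2\varepsilon<y(b')+2\varepsilon\le t+2\varepsilon.$$
So the two sets differ only in points whose height is within $2\varepsilon$ of $t$. Taking $r=r_0$ and $r=r_1$ gives the first alternative. ∎

### 5.3 Passing to the limit

On $(0,1]^2$, put
$$\psi_n(u,v)=n^{-2}\Psi(\lceil un\rceil,\lceil vn\rceil),$$
and define $\varphi_n$ from $\Phi$ in the same way. Pass to a subsequence along which both functions converge at all dyadic points. Let $\psi(u,v)$ be the supremum of $\lim\psi_n(u',v')$ over dyadic $u'\le u$ and $v'\le v$. Define $\varphi$ likewise.

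Both limits are nondecreasing in each variable. Since $|\psi_n(u,v)-\psi_n(u,v')|\le|v-v'|+1/n$, we have $\psi_n(u,\cdot)\to\psi(u,\cdot)$ uniformly for each dyadic $u$. The symmetric statement holds for $\varphi$.

Now apply Lemma 9 and let $\varepsilon\to0$. For every dyadic square $[u,u+\sigma]\times[v,v+\sigma]\subset(0,1]^2$, at least one of the following holds:
$$\begin{aligned}
\psi(u+\sigma,v')&=\psi(u,v')&&\text{for some }v'\in[v,v+\sigma],\\
\varphi(u',v+\sigma)&=\varphi(u',v)&&\text{for some }u'\in[u,u+\sigma].
\end{aligned}$$

By (T2), both functions are differentiable at almost every point $z$. For dyadic squares shrinking to such a point,
$$\psi(u+\sigma,v')-\psi(u,v')=\sigma\,\partial_u\psi(z)+o(\sigma) \tag{3}$$
uniformly in $v'$, and similarly for $\varphi$. Therefore $\partial_u\psi(z)=0$ or $\partial_v\varphi(z)=0$. By symmetry, we may assume that $\partial_u\psi=0$ on a set of measure at least $\frac12$.

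Put $M=K^3$ and $T=80M$. Take $R$ from Lemma 7, and put $\theta=1/(200R)$. Call a dyadic square of side $\sigma$ *good* if the left side of (3) is at most $\theta^2\sigma/2$ for all $v'\in[v,v+\sigma]$. By (3) and Fatou's lemma, we can fix $\sigma$ so that the good squares of side $\sigma$ have total area at least $\frac13$.

Let $U$ be the union, over these squares, of the index sets
$$\lceil un\rceil\le r<\lceil(u+\sigma)n\rceil,\qquad \lceil vn\rceil<q\le\lceil(v+\sigma)n\rceil.$$
For large $n$, telescoping in $r$ gives
$$\sum_{(r,q)\in U}\big(F(r,q)+F(r,q-1)\big)\le3\theta^2n^3.$$
At most $3\theta n^2$ terms of this sum exceed $\theta n$. By Lemma 8(2), the set $U$ contains at most $5\theta n^2$ changes.

For large $n$, the set $U$ contains at least $n^2/4$ windows of the form
$$\{r_0,\dots,r_0+2R-1\}\times\{q,\dots,q+M\}.$$
Choose one uniformly at random. The probability that its top or bottom row contains a change is at most $4R\cdot20\theta<\frac12$. By Lemma 8(1), the expectation of
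$$\sum_{r=r_0}^{r_0+2R-1}|L(r,q)\triangle L(r,q+M)|$$
is at most $40RM$. Hence some window has no change in those two rows and has this sum at most $80RM$.

In this window, at least $R$ values of $r$ satisfy $|L(r,q)\triangle L(r,q+M)|\le T$. Since the two rows contain no changes, both $L(r,q)$ and $L(r,q+M)$ increase strictly with $r$, and the same $M$ points of $B$ always lie in $L(r,q+M)\setminus L(r,q)$. Lemma 7 now gives a $K$-pair. This contradiction proves Theorem 1 for $d=2$. ∎

## 6. Theorem 1 in higher dimensions

### 6.1 Closed sets that are rarely crossed

**Lemma 10.** *Fix $m$ and $N>e\ge2$. Let $A,B\subset\mathbb R^e$ be mutually avoiding, with $|A|$ sufficiently large. Then $A$ has disjoint closed $N$-subsets $A_1,\dots,A_m$ such that every nonzero affine function has a constant nonzero sign on $A_i$ for all but at most $2e$ indices $i$.*

*Proof.* Fix $b\in B$ and order $A$ as in Lemma 5(3).

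First, given a hyperplane and a closed set $X$ with $|X|\ge N(N+e)$, we find a closed $N$-subset of $X$ strictly on one side of the hyperplane. Let $H$ be an open side whose closure contains $b$. If $|X\cap H|\ge N$, take $N$ consecutive points of the closed set $X\cap H$. Otherwise, fewer than $N+e$ points of $X$ lie outside the opposite open side. One of $N+e$ disjoint blocks of $N$ consecutive points of $X$ avoids them all.

By iteration, for any fixed $s$ and sufficiently large $|A|$, any $s$ hyperplanes all miss the hull of some closed $N$-set.

Fix $\gamma>0$ with $m(mN)^eN^2\gamma<1$. A hyperplane meeting the hull of an $N$-set meets a segment between two of its points. So by (T3), for every probability measure on the hyperplanes spanned by $A$, some closed $N$-set has its hull met with probability at most $N^2\gamma$.

By the minimax theorem, there is a random closed $N$-set whose hull is met by each fixed hyperplane spanned by $A$ with probability at most $N^2\gamma$. Take $m$ independent copies. By the union bound, there is an outcome in which no $\operatorname{conv}A_i$ is met by a hyperplane spanned by points of $\bigcup_{j\ne i}A_j$. In particular, the sets are disjoint.

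Suppose an affine function $f$ takes both signs on each of $e+1$ of the sets. Consider the cone of affine functions that, on the points of these sets, are nonnegative where $f\ge0$ and nonpositive where $f<0$. This cone is pointed and nonzero. A generator $g$ of an extreme ray vanishes at exactly $e$ of the points, by general position.

One of the $e+1$ sets therefore contains no zero of $g$. The function $g$ takes both signs on that set, and its zero hyperplane is spanned by points of the other sets. This is a contradiction.

Thus $f$ takes both signs on at most $e$ sets. If $f$ is nonzero, it has a zero in at most $e$ sets. ∎

### 6.2 The lifting step

Let $\pi:\mathbb R^d\to\mathbb R^{d-1}$ delete the last coordinate. We evaluate affine functions on $\mathbb R^{d-1}$ at points of $\mathbb R^d$ through $\pi$. Their graphs are the nonvertical hyperplanes.

**Proposition 11.** *Let $K>d\ge3$. Suppose $A\cup B\subset\mathbb R^d$ projects injectively to a set in general position, and $\pi A,\pi B$ are mutually avoiding. If $|A|$ and $|B|$ are sufficiently large, there are $K$-subsets $X\subseteq A$ and $Y\subseteq B$ such that $X\cup Y$ is an island of $A\cup B$ and no hyperplane spanned by $X$ meets $\operatorname{conv}Y$.*

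This implies Theorem 1 by induction on $d$. Choose generic coordinates, take a very large pair in $\pi P$ by the induction hypothesis, and lift it to an island $A\cup B$ of $P$. Apply Proposition 11 to obtain large sets $X,Y$. Then apply it to these sets with their roles exchanged. The first avoidance condition passes to subsets, so the result is a $K$-pair.

To prove Proposition 11, suppose there are arbitrarily large counterexamples. From them we construct a compact subset of the unit square with contradictory properties.

### 6.3 Patterns

Fix a large $N$, and let $m$ be sufficiently large in terms of $N$ and $d$. Take a very large counterexample. Apply Lemma 10 to $\pi A$ and to $\pi B$, obtaining many more than $m$ sets on each side. Their lifts $A_i\subseteq A$ and $B_j\subseteq B$ are called *cells*.

Label the points of each cell $1,\dots,N$ in the order given by Lemma 5(3) in the projection. Then any interval of labels in $A_i$, together with any interval of labels in $B_j$, gives an island.

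A *pattern* is a pair $(U,V)$ of subsets of $[N]$. A nonvertical hyperplane *realizes* this pattern on a collection of cells if it contains none of their points, and the labels below it are exactly $U$ in each $A$-cell and exactly $V$ in each $B$-cell.

By the product Ramsey theorem, we can keep $m$ cells on each side so that:

**(H1)** The set of patterns realizable on $d+1$ of the $A$-cells together with $d+1$ of the $B$-cells does not depend on the choice of cells.

**(H2)** For each set of $d$ labels, consider the hyperplane through the corresponding points of $A_i$. The set of labels of $B_j$ below it does not depend on $i$ or $j$.

The hyperplanes in (H2) are nonvertical because the projection is in general position.

Let $\Gamma_N$ be the set of patterns in (H1). Realizing a pattern amounts to solving strict linear inequalities in $d$ unknowns. By Helly's theorem, every pattern in $\Gamma_N$ is realized on all $2m$ cells at once.

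The sets $U$ occurring in $\Gamma_N$ form a chain. Indeed, if two were incomparable, the difference of the functions realizing them would take both signs on every $A$-cell, contrary to Lemma 10. The same holds for the sets $V$.

We can therefore assign *ranks* $1,\dots,N$ to the labels on each side so that all the sets $U,V$ that occur are initial segments. The rank order may be unrelated to the label order. We identify $(U,V)$ with $(|U|,|V|)$, so that $\Gamma_N\subseteq\{0,\dots,N\}^2$. It contains $(0,0)$ and $(N,N)$.

**Lemma 12.**

1. *If $(p,q),(p',q')\in\Gamma_N$, then the points of $A_1$ with ranks in $(p,p']$, together with the points of $B_1$ with ranks in $(q,q']$, form an island.*
2. *Let a hyperplane be spanned by points of $A_1$, one of which has rank $s$. Then, for some $q$, the points of $B_1$ below it are exactly those of rank at most $q$. Moreover, there are $(p,q),(p',q)\in\Gamma_N$ with $p<s\le p'$.*
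3. *Let $(p_1,q_1),(p_2,q_2)\in\Gamma_N$, with $p_1<p_2$ and $q_1<q_2$. Then there are $(p,q),(p',q')\in\Gamma_N$ satisfying one of the following:*
$$p_1\le p\le p'\le p_2,\qquad q\ge q_2,\qquad q'\le q_1; \tag{4}$$
$$q_1\le q\le q'\le q_2,\qquad p\ge p_2,\qquad p'\le p_1. \tag{5}$$

*Proof.* (1) Intersect the island $A_1\cup B_1$ with two halfspaces.

(2) Let $f_i$ define the corresponding hyperplane for $A_i$, and let $a_i\in A_i$ have rank $s$. Let $V$ be the label set given by (H2).

Consider the cone of affine functions on $\mathbb R^d$ with nonnegative $x_d$-coefficient that, on $B_1,\dots,B_{d+1}$, are nonpositive at labels in $V$ and nonnegative at the other labels. This cone is pointed, and its number of extreme rays is bounded in terms of $N$ and $d$.

The function $x_d-f_i$ lies in the interior of the cone and vanishes at $a_i$. Hence some extreme generator is positive at $a_i$. Since $m$ is large, one generator is positive at $a_i$ for at least $d+(d+1)2^N$ indices $i$. Add to it a small positive multiple of $x_d-f_1$.

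The zero set of the resulting function is a nonvertical hyperplane. It has those points $a_i$ above it, and exactly the labels $V$ below it in $B_1,\dots,B_{d+1}$. It contains points of at most $d$ of the $A$-cells. By pigeonhole, it realizes a single pattern $(U,V)$ on $d+1$ of the selected $A$-cells together with $B_1,\dots,B_{d+1}$.

Thus $(U,V)\in\Gamma_N$ and $|U|<s$. In particular, $V$ is an initial segment of ranks. Using generators negative at $a_i$ similarly gives $(U',V)\in\Gamma_N$ with $|U'|\ge s$.

(3) Let $f_1,f_2$ realize the two patterns on all cells. The function $g=f_2-f_1$ is positive at some point of every cell. By Lemma 10, after discarding at most $2d$ cells on each side, it is positive on all remaining cells.

Choose an affine function $\phi$ that is negative on $\pi A$ and positive on $\pi B$. Let $\alpha$ and $\beta$ be medians of $|\phi|/g$ over the points of the remaining $A$-cells and $B$-cells, respectively.

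Suppose $\alpha\le\beta$. By Lemma 10, the nonzero function $\phi+\alpha g$ is positive throughout at least $m/3$ of the remaining $A$-cells. Likewise, $\phi-\alpha g$ is positive throughout at least $m/3$ of the remaining $B$-cells. Put
$$w=\frac{\phi+\alpha g}{2\alpha}.$$
On these $A$-cells we have $0<w<g/2$, so
$$f_1<f_1+w<f_2-w<f_2.$$
On these $B$-cells we have $w>g$, so $f_1+w>f_2$ and $f_2-w<f_1$.

By pigeonhole, the graphs of $f_1+w$ and $f_2-w$ both realize patterns on a common choice of $d+1$ of these cells from each side. These two patterns satisfy (4). If $\beta\le\alpha$, the symmetric argument gives (5). ∎

### 6.4 The limiting pattern set

Let $N\to\infty$ along a subsequence for which $\Gamma_N/N$ converges in the Hausdorff metric to a compact set $\Gamma\subseteq[0,1]^2$. It contains $(0,0)$ and $(1,1)$. By compactness, Lemma 12(3) also holds for $\Gamma$.

If the row $\{p:(p,t)\in\Gamma\}$ is nonempty, write $\lambda(t)$ and $\rho(t)$ for its minimum and maximum. Any condition on $\lambda(t)$ or $\rho(t)$ includes the requirement that the row is nonempty.

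A *basic box* is a rectangle $[p,p']\times[q,q']$ with $p<p'$, $q<q'$ and $(p,q),(p',q')\in\Gamma$. A *box* is a finite intersection of basic boxes that has nonempty interior. By Lemma 12(1), every box is a limit of scaled products of rank intervals that give islands in $A_1\cup B_1$.

Put $\eta=1/(4K)$. The *core* of a box is its concentric copy scaled by $1-2\eta$. The next two claims are where we use the assumption that our sets are counterexamples.

**Claim A.** *The core of every box contains a point $(s,t)$ with $\lambda(t)\le s\le\rho(t)$.*

Take islands approximating the box. Divide the $A$-part of each into blocks of $K$ points consecutive in label order, ignoring a remainder. Only a fraction $2\eta+o(1)<1/K$ of its points have scaled ranks outside the horizontal range of the core. So some block $X$ contains no such point. Choose a block $Y$ in the $B$-part similarly.

The set $X\cup Y$ is an intersection of two islands, so it is an island. By assumption, some hyperplane spanned by $X$ meets $\operatorname{conv}Y$, and hence separates two points of $Y$. Apply Lemma 12(2) to it. The resulting $s$ is a rank in $X$, and $q$ lies between two ranks in $Y$. Passing to a convergent subsequence proves the claim.

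**Claim B.** *For every $\gamma>0$, there is no infinite family of basic boxes of width at least $\gamma$ with pairwise disjoint vertical ranges.*

Otherwise, choose $L=\binom Kd+1$ of them whose left endpoints differ by at most $\gamma/(10K)$, and whose right endpoints do too. Approximate them by islands with $A$-parts $I_1,\dots,I_L$ and $B$-parts $J_1,\dots,J_L$. The latter are disjoint intervals of ranks.

The union of the sets $I_l$ has at least $(\gamma-o(1))N$ points. At most $(\gamma/(5K)+o(1))N$ of them lie outside the intersection of the sets $I_l$. So some block $X$ of $K$ points, consecutive in the label order of the union, lies in every $I_l$.

Choose $K$ points $Y_l$ consecutive in the label order of $J_l$. Each $X\cup Y_l$ is an island. By Lemma 12(2), each of the $\binom Kd$ hyperplanes spanned by $X$ meets at most one $\operatorname{conv}Y_l$. Some $\operatorname{conv}Y_l$ therefore misses all of them, contrary to our assumption. This proves the claim.

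**Splitting boxes.** Given a box $Q$, take $(s,t)$ from Claim A. Define its *lower child* and *upper child* to be
$$Q\cap\big([0,\rho(t)]\times[0,t]\big)\qquad\text{and}\qquad Q\cap\big([\lambda(t),1]\times[t,1]\big).$$
Both are boxes. Their vertical ranges cover that of $Q$, and their heights are at most $1-\eta$ times that of $Q$. By repeated splitting, every open interval in the vertical range of $Q$ contains the vertical range of a box inside $Q$.

**Claim C.** *Let $Q$ be a box with horizontal range $[p,p']$. The set of $t$ with $\rho(t)\ge p'$ is nowhere dense in the vertical range of $Q$. So is the set of $t$ with $\lambda(t)\le p$.*

Suppose the first set is dense in some interval in that range. Then it is dense in the vertical range of a box $Q_0\subseteq Q$. Let $p_0<p'$ be the left endpoint of $Q_0$. Let $Q_{j+1}$ be the lower child of $Q_j$, and let $(s_j,t_j)$ be the point used to split $Q_j$.

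All these boxes have left endpoint $p_0$ and right endpoint at most $p'$. Thus $t_0>t_1>\cdots$, and
$$\lambda(t_j)\le s_j\le p'-\eta(p'-p_0).$$
Choose $t'_j\in(t_{j+1},t_j)$ with $\rho(t'_j)\ge p'$. The basic boxes
$$[\lambda(t_{j+1}),\rho(t'_j)]\times[t_{j+1},t'_j]$$
contradict Claim B. The second assertion follows symmetrically, using upper children.

**Claim D.** *There are no points $(p,q),(p',q')\in\Gamma$ with $0<p\le p'<1$ and $q>q'$.*

Suppose there are. Splitting the box $[p',1]\times[q',1]$ and applying Claim A shows that the rows with $\rho(t)\ge p'$ are dense in $[q',1]$. On the interval $(q',q)$, this contradicts Claim C for the box $[0,p]\times[0,q]$.

**Conclusion.** Apply Claim C to the unit square. It gives an open interval $J\subset(0,1)$ such that every point of $\Gamma$ with second coordinate in $J$ has first coordinate in $(0,1)$. By splitting, the nonempty rows are dense. So we can choose $(p_1,q_1),(p_2,q_2)\in\Gamma$ with $q_1<q_2$ in $J$. Claim D gives $p_1<p_2$.

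Apply Lemma 12(3) to these two points of $\Gamma$. Alternative (4) contradicts Claim D directly. In alternative (5), we have $q,q'\in J$, so $p,p'\in(0,1)$.

- If $q<q_2$, the points $(p_2,q_2)$ and $(p,q)$ contradict Claim D.
- If $q=q_2$, then $q'=q_2$, and the points $(p',q_2)$ and $(p_1,q_1)$ contradict Claim D.

This proves Proposition 11 and completes the proof of Theorem 1. ∎
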